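# ALIA: Aggregation of Local Interventions learns DNF at Any temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that polynomial-size DNF formulas can be learned in polynomial time when the inputs follow a Markov random field of bounded order and width, at every fixed temperature. Random examples suffice once the external field has been randomly perturbed. With membership queries, no perturbation is needed. The field is unknown to the learner, its graph may have unbounded degree, and no mixing or decay of correlations is assumed. This extends the theorems of Kalai, Samorodnitsky and Teng and of Jackson beyond product distributions. In the perturbed model, the previous polynomial-time result for such fields covered only juntas. Our learner is a layered network whose hidden neurons are merged in pairs and pruned, and whose output is trained by expert aggregation. Its neurons measure the effect of forcing a few coordinates, and these effects take the place of Fourier coefficients.

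## 1. Introduction

Learning formulas in disjunctive normal form (DNF) has been a central problem of learning theory since Valiant (1984). Two theorems give polynomial-time algorithms for the whole class. Jackson (1997) learns DNF with membership queries under product distributions. Kalai, Samorodnitsky and Teng (2009) learn DNF from random examples alone, provided that the biases of the product distribution are slightly perturbed at random. Both proofs use the Fourier basis, and therefore the independence of the coordinates. Markov random fields are the standard model of dependent coordinates. Chandrasekaran and Klivans (2025) carried the perturbed model over to these fields, for targets that depend on logarithmically many variables. The case of DNF was left open.

In this paper we settle it, and we extend Jackson's theorem to the same fields. We start from the architecture of CHANI, the spiking network of Jaffard, Vaiter and Reynaud-Bouret (2024). There, a hidden neuron stands for a set of features, each layer merges pairs of sets from the previous one, and sets with weak correlation are pruned. Weights are trained by expert aggregation, and local regret bounds add up to a global guarantee. We keep this scheme and change what a neuron measures. At low temperature almost every small set of coordinates can be correlated, so pruning by correlation removes nothing. Our network, ALIA, measures how the average label responds when a few coordinates are *forced* to given values. This response can be estimated from passive examples, and only polynomially many responses are large.

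**Contributions.** To our knowledge, these are the first polynomial-time algorithms for DNF under general Markov random fields of bounded width.

- Theorem 1 learns DNF from random examples under an unknown field whose external field is perturbed.
- Theorem 12 learns DNF with membership queries under every unknown field of bounded order and width.
- Both rest on facts that need no decay of correlations. Few effects are large (Proposition 5). A bounded function that shares the effects of a DNF is close to it (Proposition 9). The large effects of a function that we can evaluate can be found efficiently (Proposition 10). For Theorem 1 we also show that, after perturbation, large effects are inherited by sub-patterns (Theorem 7).

**Related work.** For the fields considered here, enumerating the short terms as in Verbeurgt (1990) learns an $s$-term DNF to error $\varepsilon$ in time $n^{O(\log(s/\varepsilon))}$. Chandrasekaran, Gaitonde, Moitra and Vasilyan (2026) and Feng, Yang, Yu and Zhang (2026) learn the larger class $\mathsf{AC}^0$ under graphical models. Their algorithms take quasi-polynomial time and need conditions of high-temperature type. With membership queries, Heidari and Khardon (2025) learn DNF under a class of tree-structured Bayesian networks, by bounding the spectral norm of conjunctions in an adapted basis. Awasthi, Feldman and Kanade (2013) use local queries to learn sparse polynomials and shallow decision trees under locally smooth distributions. A DNF is in general not a sparse polynomial, so methods that recover such a polynomial do not apply to it.

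Several of our tools are borrowed. Growing large coefficients level by level, with an anti-concentration bound to justify it, is the method of Kalai, Samorodnitsky and Teng (2009). They also showed that, under a product distribution, a DNF is determined by its large Fourier coefficients. Feldman (2012) turned this into the construction of a bounded function with prescribed coefficients, in the spirit of Trevisan, Tulsiani and Vadhan (2009), and our output neuron follows that plan. Reweighting by the exponential of a local energy appears in interaction screening (Vuffray, Misra, Lokhov and Chertkov, 2016). We also use the coupling of Edwards and Sokal (1988), the algorithm of Kushilevitz and Mansour (1993), and the field estimator of Klivans and Meka (2017). Our contribution is the replacement of Fourier coefficients by effects, together with the four facts above.

## 2. Presentation of the learning algorithm

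The boxes titled "Intuition & Sketch" are informal, and no proof relies on them. The main symbols are collected in Appendix A.

### 2.1 Notation relative to the examples

Inputs are points $x\in\{-1,1\}^n$. For $U\subseteq[n]$ let $\chi_U(x)=\prod_{i\in U}x_i$. Every real function on the cube has a unique expansion $h=\sum_U\hat h(U)\chi_U$.

A *field of order $r$* is a distribution
$$D(x)\propto \exp H(x),\qquad H=\sum_{1\le |A|\le r}\kappa_A\chi_A .$$
Its *width* is $\max_i\sum_{A\ni i}|\kappa_A|$. Ising models are the fields of order 2, and lowering the temperature multiplies the width by a constant.

A *pattern* $Q=(S,q)$ assigns values $q\in\{-1,1\}^S$ to a set $S\subseteq[n]$, called its support. We regard it as a set of $|Q|=|S|$ literals, and we put $\bar Q=(S,-q)$. The point $x^Q$ is $x$ with the coordinates in $S$ overwritten by $q$. The target $f$ is a DNF with at most $s$ *terms*. Each term is a pattern $T$, and $f(x)=1$ if $x^T=x$ for some term, while $f(x)=0$ otherwise.

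In this section $D$ has order $r$ and width at most $\lambda$, and $H$ is given to the algorithm. The latter requirement is removed in Appendix C.3. For an accuracy $\varepsilon\in(0,1)$ and a failure probability $\delta\in(0,1)$, set
$$w=\Big\lceil\frac{\ln(8s/\varepsilon)}{\ln(1+e^{-2\lambda})}\Big\rceil,\qquad \gamma=\frac{\varepsilon}{24\,s\,2^w},\qquad \Lambda=\big(3e^{2\lambda 3^r}\big)^w. \tag{1}$$
A term is *short* if $|T|\le w$. The word "polynomial" always treats the order, the width and the perturbation size as constants. Thus $2^w$, $1/\gamma$ and $\Lambda$ are polynomial in $s/\varepsilon$. Arithmetic operations and exponentials have unit cost.

### 2.2 The detectors

For a function $h$ and a pattern $Q$, define
$$\Delta_Qh(x)=\sum_{Q'\subseteq Q}(-1)^{|Q|-|Q'|}h(x^{Q'}),\qquad a_h(Q)=\mathbb E_D[\Delta_Qh].$$
We call $a_h(Q)$ the *effect* of $Q$ on $h$. In particular $a_h(\emptyset)=\mathbb E_Dh$. The neuron attached to $Q=(S,q)$ computes the *detector*
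$$\varphi_Q(x)=\chi_S(q)\,\chi_S(x)\,\exp\big(H(x^{\bar Q})-H(x)\big).$$
For $B\ge1$, let $W_B(h)=\sum_U|\hat h(U)|B^{|U|}$. Appendix B.2 proves that, for all patterns $T$ and all patterns $Q,R$ with disjoint supports,
$$h(x^T)=\sum_{Q'\subseteq T}\Delta_{Q'}h(x),\qquad \Delta_{Q\cup R}=\Delta_R\Delta_Q, \tag{2}$$
$$a_h(Q)=\mathbb E_D[h\,\varphi_Q], \tag{3}$$
$$W_B(\varphi_Q)\le\big(Be^{2\lambda B^r}\big)^{|Q|}. \tag{4}$$
Hence $|\varphi_Q|\le W_3(\varphi_Q)\le\Lambda$ whenever $|Q|\le w$. By (3), the effect $a_f(Q)$ is the mean of a bounded function of one labelled example.

> **Intuition & Sketch 1 (Forcing versus observing).** In an ordered phase, all spins tend to follow a common sign. Observing $x_1=1$ then says something about every other spin, so a function of the common sign is correlated with a huge number of patterns. Forcing $x_1=1$ leaves the other spins untouched and has almost no effect on such a function.

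### 2.3 The hidden layers

Fix a threshold $\tau\in(0,\gamma]$ and let $L=\lceil\log_2w\rceil$. The set $J_0$ consists of the $2n$ patterns of size one. For $l=0,\dots,L$, we compute from fresh examples an estimate $\tilde a(Q)$ of $a_f(Q)$, within $\tau/4$, for each $Q\in J_l$. We then prune and merge:
$$\hat J_l=\{\emptyset\}\cup\{Q\in J_l:\ |\tilde a(Q)|\ge 3\tau/4\},$$
$$J_{l+1}=\{Q_1\cup Q_2:\ Q_1,Q_2\in\hat J_l\text{ have disjoint supports and }|Q_1|+|Q_2|\le w\}.$$
The algorithm aborts if some $\hat J_l$ has more than $1+4\Lambda/\tau^2$ elements.

### 2.4 The output neuron

#### 2.4.1 Expert aggregation

At each input $x$ there are two experts, which predict $0$ and $1$. In round $m$ they receive the gains $0$ and $u_m(x)$, where $u_m$ is a signed detector. The exponentially weighted average (EWA) gives expert $1$ the weight
$$g_m(x)=\frac1{1+\exp\big(-\eta\sum_{j<m}u_j(x)\big)},\qquad \eta=\frac{4\gamma}{\Lambda^2}. \tag{5}$$
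The function $g_m$ is the current hypothesis, and it can be evaluated at any point.

#### 2.4.2 Searching for large effects

The hypothesis may have large effects that the target lacks. We find them with a procedure $\mathrm{Search}(h,\delta')$, which takes a function $h$ with values in $[0,1]$ that we can evaluate. Put
$$\beta=\frac{\gamma}{4\Lambda},\qquad d=\Big\lceil\log_2\frac{2\Lambda}{\gamma}\Big\rceil,\qquad K=\Big\lceil\frac1\beta\ln\frac{2(2n+1)^w}{\delta'}\Big\rceil .$$
The procedure repeats the following steps $K$ times.

1. Take a fresh input $x\sim D$. Independently for each $A$ with $1\le|A|\le r$, declare $A$ *closed* with probability $\exp(-|\kappa_A|-\kappa_A\chi_A(x))$, and *open* otherwise.
2. Let $I$ be the set of coordinates that lie in no open set. Let $h_\varrho$ be the function on $\{-1,1\}^I$ obtained from $h$ by fixing the other coordinates to their values in $x$.
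3. Run the Kushilevitz–Mansour algorithm on $h_\varrho$ with failure probability $\delta'/(2K)$. It returns at most $16/\beta^2$ sets, among them every $V\subseteq I$ with $|\hat h_\varrho(V)|\ge\beta$.
4. For each returned $V$ with $|V|\le w+d$, output all patterns of size at most $w$ supported in $V$.

#### 2.4.3 Weights update

The output neuron starts from a list $\mathcal J$ of patterns of size at most $w$. In round $m$ it forms $\mathcal L_m=\mathcal J\cup\mathrm{Search}(g_m,\delta')$. For each $Q\in\mathcal L_m$ it estimates $\mathbb E_D[(f-g_m)\varphi_Q]$ within $\gamma/2$, using fresh examples.

If some estimate has absolute value at least $3\gamma/2$, it picks such a pattern $Q_m$ and sets $u_m=\pm\varphi_{Q_m}$, with the sign of that estimate. Otherwise it stops and returns the classifier $\mathbb 1\{g_m\ge1/2\}$.

### 2.5 The complete ALIA algorithm

**Algorithm 1 (ALIA).**

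1. Build $\hat J_0,\dots,\hat J_L$ as in Section 2.3, and set $\mathcal J=\hat J_L$.
2. Run at most $M=\lceil\Lambda^2/\gamma^2\rceil$ rounds of Section 2.4.3, with $\delta'=\delta/(4M)$. Abort if none of them stops.

Sample sizes are chosen by Hoeffding's inequality and a union bound. The estimates of one hidden layer are all accurate except with probability $\delta/(2L+2)$. Those of one output round are all accurate except with probability $\delta/(4M)$.

Because of the abort rules, the running time and the number of examples are always bounded by a polynomial in $n,s,1/\varepsilon,1/\tau$ and $\ln(1/\delta)$. This bound does not depend on $H$ or $f$.

## 3. Main theoretical results

We state the main theorem first, then its assumptions, and then the intermediate results on which it rests.

### 3.1 Main theorem

**Theorem 1.** *Fix $r\ge1$, $\lambda_0>0$ and $\sigma>0$, and suppose that Assumptions 2, 3 and 4 hold. There is an algorithm that receives $n,s,\varepsilon,\delta$ and independent examples $(x,f(x))$ with $x\sim D_\theta$, runs in time polynomial in $n,s,1/\varepsilon,1/\delta$, and with probability at least $1-\delta$ returns a classifier $c$ such that*
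$$\mathbb P_{x\sim D_\theta}\big(c(x)\ne f(x)\big)\le\varepsilon .$$
*The probability is over $\theta$, the examples and the coins of the algorithm. The algorithm is given neither $H^0$ nor $\theta$.*

The theorem covers decision trees with $s$ leaves and juntas on $O(\log n)$ variables, since both are small DNFs. It covers CNF formulas by negating the labels.

### 3.2 Framework

**Assumption 2 (Bounded width).** The base energy $H^0$ has order $r$ and width at most $\lambda_0$.

No condition is placed on the signs of the couplings or on the graph.

**Assumption 3 (Perturbed external field).** The variables $\theta_1,\dots,\theta_n$ are independent, take values in $[-1,1]$, and have densities bounded by $1/\sigma$. They are drawn once, and the inputs follow $D_\theta(x)\propto\exp(H^0(x)+\theta\cdot x)$.

For instance, each $\theta_i$ may be uniform on an interval of small constant length.

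**Assumption 4 (Fixed target).** The target $f$ is a DNF with at most $s$ terms. Both $f$ and $H^0$ are chosen before $\theta$ is drawn.

### 3.3 Hidden layers behavior

Apart from Theorem 7, the results of Sections 3.3 and 3.4 concern an arbitrary field $D$ of order $r$ and width at most $\lambda$. The first one bounds the size of the layers.

**Proposition 5.** *For every real function $h$,*
$$\sum_{|Q|\le w}a_h(Q)^2\le\Lambda\,\mathbb E_D[h^2].$$

Pruning must also spare the patterns that we need. The following property ensures this.

**Definition 6.** The pair $(D,f)$ is *$(\gamma',\tau')$-hereditary* if, for every short term $T$ and all $Q'\subseteq Q\subseteq T$,
$$|a_f(Q)|\ge\gamma'\quad\Longrightarrow\quad|a_f(Q')|\ge\tau'.$$

**Theorem 7.** *Suppose that Assumptions 2, 3 and 4 hold, with $\lambda\ge\lambda_0$. Let $B=8e/\sqrt\sigma$ and $\Gamma=(11B^2e^{2\lambda B^r})^w$. For all $\gamma',\tau'>0$, the pair $(D_\theta,f)$ is $(\gamma',\tau')$-hereditary with probability at least*
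$$1-s\,3^w\,\Gamma\sqrt{\tau'}/\gamma'.$$

**Corollary 8.** *Suppose that $(D,f)$ is $(\gamma,\tau)$-hereditary. With probability at least $1-\delta/2$, the construction of the hidden layers does not abort, and $\hat J_L$ contains every sub-pattern $Q$ of a short term such that $|a_f(Q)|\ge\gamma$.*

Corollary 8 follows from Proposition 5, and Theorem 7 supplies its hypothesis.

> **Intuition & Sketch 2 (Why effects are inherited).** Suppose that forcing a few coordinates changes the mean of a function $u$. Then $u$ is correlated with some small set $V$ of coordinates. As a function of $\theta_V$, the mean of $u$ is therefore a non-negligible exponential polynomial divided by a normalizing constant. Such a polynomial is rarely close to zero.

### 3.4 Output neuron behavior

The hidden layers need not contain any term of $f$. The next result shows that matching effects is enough.

**Proposition 9.** *Let $g$ take values in $[0,1]$. Suppose that $|a_f(Q)-a_g(Q)|\le2\gamma$ for $Q=\emptyset$ and for every sub-pattern $Q$ of a short term. Then $\mathbb E_D|f-g|\le\varepsilon/2$.*

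> **Intuition & Sketch 3 (Why dependence does no harm).** Forcing a term makes $f$ equal to $1$, whatever the other coordinates are. If $g$ has the same effects, then forcing the term makes the mean of $g$ almost $1$. Since $g\le1$, the function $g$ is almost $1$ wherever the term holds. As $g$ and $f$ also have the same mean, $g$ is almost $0$ elsewhere. The argument never compares $\mathbb E_D[f\chi_U]$ with $\mathbb E_D[g\chi_U]$, so long-range correlations play no role in it.

**Proposition 10.** *Let $h$ take values in $[0,1]$. With probability at least $1-\delta'$, the output of $\mathrm{Search}(h,\delta')$ contains every pattern $Q$ with $|Q|\le w$ and $|a_h(Q)|\ge\gamma$. The procedure runs in time polynomial in $n,s,1/\varepsilon$ and $\ln(1/\delta')$, counting an evaluation of $h$ as one step.*

**Theorem 11.** *Suppose that $\mathcal J$ contains $\emptyset$ and every sub-pattern $Q$ of a short term such that $|a_f(Q)|\ge\gamma$. With probability at least $1-\delta/2$, the output neuron stops within $M$ rounds and returns a classifier of error at most $\varepsilon$ under $D$.*

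Together, Corollary 8 and Theorem 11 show that ALIA learns every hereditary pair when $H$ is known.

### 3.5 Discussion about the assumptions

Without a perturbation or queries, the case $H^0=0$ contains the problem of learning parities of $\log_2 n$ variables under the uniform distribution. Statistical query algorithms need $n^{\Omega(\log n)}$ queries or inverse tolerance for it (Blum et al., 1994).

The width may be any constant. It may therefore lie in the range where approximating the partition function is NP-hard (Sly and Sun, 2014). ALIA never has to generate a sample of the field from scratch, because it only modifies the inputs that it is given.

The degree of our polynomial bound depends on $r$, $\lambda_0$ and $\sigma$, and we have not tried to optimize it. The returned classifier is a threshold of detectors and not a DNF.

## 4. Additional result in a more general framework

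The perturbation serves only to build the list $\mathcal J$. If the learner may evaluate $f$ at points of its choice, then $\mathrm{Search}$ builds this list directly.

**Theorem 12.** *Fix $r\ge1$ and $\lambda_0>0$. Let $D$ be any unknown field of order $r$ and width at most $\lambda_0$, and let $f$ be any DNF with at most $s$ terms. There is an algorithm that uses independent samples of $D$ and membership queries to $f$, runs in time polynomial in $n,s,1/\varepsilon,1/\delta$, and with probability at least $1-\delta$ returns a classifier of error at most $\varepsilon$ under $D$.*

For $r=1$ this is Jackson's theorem for product distributions whose marginals are bounded away from $0$ and $1$.

## Conclusion

We have shown that the query theorem and the smoothed theorem for DNF both extend from product distributions to Markov random fields of bounded order and width, at every fixed temperature. The network is built by merging, pruning and expert aggregation, and its neurons measure effects in place of correlations. Our proofs do not cover fields with hard constraints, fields with hidden variables, or dense spin glasses of unbounded width. These are natural next cases.

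## Appendix A. Notations

| Notation | Description |
|---|---|
| $r$, $\lambda$ | order and width bound of the field |
| $\kappa_A$ | coupling of the set $A$ |
| $x^Q$ | the point $x$ with the pattern $Q$ forced |
| $a_h(Q)$, $\varphi_Q$ | effect of $Q$ on $h$, detector of $Q$ |
| $W_B$ | Fourier $\ell_1$ norm with weights $B^{\lvert U\rvert}$ |
| $w$, $\gamma$, $\Lambda$ | length cutoff, matching accuracy, detector bound |
| $\tau$ | pruning threshold |
| $J_l$, $\hat J_l$ | layer $l$ before and after pruning |
| $g_m$, $u_m$ | hypothesis and gain in round $m$ |

## Appendix B. Proofs of the results valid for every field

### B.1 Preliminary propositions

We use three published results.

**Proposition 13** (Cesa-Bianchi and Lugosi, 2006, Theorem 2.2, after shifting and rescaling the gains). *Let $u_1,\dots,u_M\in[-\Lambda,\Lambda]$, $\eta>0$ and $g_m=1/(1+\exp(-\eta\sum_{j<m}u_j))$. For $b\in\{0,1\}$,*
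$$\sum_{m=1}^M(b-g_m)u_m\le\frac{\ln2}{\eta}+\frac{\eta M\Lambda^2}{8}.$$

**Proposition 14** (Kushilevitz and Mansour, 1993; see Feldman, 2012, for real-valued functions). *Given oracle access to $h:\{-1,1\}^k\to[-1,1]$ and $\beta,\delta'>0$, one can compute in time polynomial in $k,1/\beta,\ln(1/\delta')$ a list of at most $16/\beta^2$ sets that, with probability at least $1-\delta'$, contains every $V$ with $|\hat h(V)|\ge\beta$.*

**Proposition 15** (Klivans and Meka, 2017). *Fix $r$ and $\lambda$. From independent samples of a field of order $r$ and width at most $\lambda$, one can compute in time polynomial in $n,1/\zeta,\ln(1/\delta')$ couplings $(\tilde\kappa_A)_{1\le|A|\le r}$ such that $\sum_A|\tilde\kappa_A-\kappa_A|\le\zeta$ with probability at least $1-\delta'$.*

### B.2 Proof of (2), (3) and (4)

For a literal $\ell$, let $F_\ell h(x)=h(x^{\{\ell\}})$. These operators commute when the literals concern different coordinates, and $\Delta_Q=\prod_{\ell\in Q}(F_\ell-\mathrm{Id})$. This gives the second identity in (2). The first follows by expanding $\prod_{\ell\in T}\big(\mathrm{Id}+(F_\ell-\mathrm{Id})\big)$.

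Let $Q=(S,q)$, and write a point as $(y,z)$ with $y\in\{-1,1\}^S$. If $x_i=q_i$ for some $i\in S$, the summands of $\Delta_Qh(x)$ cancel in pairs. At the remaining points,
$$\Delta_Qh(-q,z)=\sum_y\chi_S(q)\chi_S(y)h(y,z).$$
Hence
$$a_h(Q)=\sum_{y,z}D(y,z)\,h(y,z)\,\chi_S(q)\chi_S(y)\,\frac{D(-q,z)}{D(y,z)},$$
which is (3).

Since $\chi_U\chi_V=\chi_{U\triangle V}$ and $B\ge1$, the norm $W_B$ is submultiplicative. In particular $W_B(e^u)\le e^{W_B(u)}$. Put
$$H_S=\sum_{A\cap S\ne\emptyset}\kappa_A\chi_A,\qquad b_S=\sum_{A\cap S\ne\emptyset}|\kappa_A|\le\lambda|S|.$$
Then $H(x^{\bar Q})-H(x)=H_S(x^{\bar Q})-H_S(x)$. Each of the two functions on the right has norm at most $\lambda|S|B^r$. As $W_B(\chi_S)=B^{|S|}$, we obtain (4). ∎

### B.3 Proof of Proposition 9

Let $T$ be a short term and let $\mathbb 1_T$ be its indicator. We have $x^T=x$ when $\mathbb 1_T(x)=1$. Also $1-g\ge0$, and $f(x^T)=1$ for every $x$. Using (2) in the last equality,
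$$\mathbb E_D[\mathbb 1_T(1-g)]\le\mathbb E_D[1-g(x^T)]=\mathbb E_D[f(x^T)-g(x^T)]=\sum_{Q\subseteq T}\big(a_f(Q)-a_g(Q)\big)\le2^{w+1}\gamma .$$

Given all the other coordinates, a coordinate takes a specified value with probability at most $1/(1+e^{-2\lambda})$. By averaging, the same holds given any subset of the other coordinates. So a term that is not short has probability at most $(1+e^{-2\lambda})^{-w}\le\varepsilon/(8s)$. Summing over the terms,
$$\mathbb E_D[f(1-g)]\le s\,2^{w+1}\gamma+\varepsilon/8 .$$

Finally, $|f-g|=2f(1-g)+(g-f)$, and the hypothesis for $Q=\emptyset$ gives $\mathbb E_D[g-f]\le2\gamma$. Therefore
$$\mathbb E_D|f-g|\le4s2^w\gamma+\varepsilon/4+2\gamma\le6s2^w\gamma+\varepsilon/4=\varepsilon/2.\qquad∎$$

### B.4 Proof of Proposition 5

Let $Q'=(S',q')$. The function $\Delta_{Q'}\chi_U$ vanishes unless $S'\subseteq U$, and in that case it equals $\chi_{U\setminus S'}(x)\prod_{i\in S'}(q'_i-x_i)$. Summing over all patterns, for every $x$,
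$$\sum_{Q'}|\Delta_{Q'}\chi_U(x)|=\prod_{i\in U}\big(1+|1-x_i|+|-1-x_i|\big)=3^{|U|}.$$
Consequently $\sum_{Q'}|a_u(Q')|\le W_3(u)$ for every function $u$.

Let $G$ be the Gram matrix in $L^2(D)$ of the detectors of size at most $w$. By (3),
$$G(Q,Q')=\mathbb E_D[\varphi_Q\varphi_{Q'}]=a_{\varphi_Q}(Q').$$
So the absolute values in row $Q$ sum to at most $W_3(\varphi_Q)\le\Lambda$. As $G$ is symmetric, its operator norm is at most $\Lambda$.

Put $v_Q=a_h(Q)$. By (3) and the Cauchy–Schwarz inequality,
$$\|v\|_2^2=\mathbb E_D\Big[h\sum_Qv_Q\varphi_Q\Big]\le\sqrt{\mathbb E_D[h^2]}\,\sqrt{v^\top Gv}\le\sqrt{\Lambda\,\mathbb E_D[h^2]}\;\|v\|_2 .$$
The claim follows. ∎

### B.5 Proof of Proposition 10

Consider one repetition. Let $\omega$ be the family of open sets, and let $\varrho=(\omega,x_{[n]\setminus I})$.

**The free coordinates are uniform.** The joint probability of $(x,\omega)$ is proportional to a product over the sets $A$. A closed set contributes
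$$e^{\kappa_A\chi_A(x)}\,e^{-|\kappa_A|-\kappa_A\chi_A(x)}=e^{-|\kappa_A|},$$
which does not depend on $x$. An open set contributes a function of $x_A$, and it is disjoint from $I$. So the joint probability does not depend on $x_I$. Given $\varrho$, the vector $x_I$ is therefore uniform on $\{-1,1\}^I$.

**An effect is an average of restricted Fourier coefficients.** Fix $Q=(S,q)$ with $|S|\le w$ and $|a_h(Q)|\ge\gamma$. The event $S\subseteq I$ says that every set meeting $S$ is closed. With the notation of Appendix B.2,
$$\mathbb P(S\subseteq I\mid x)=\exp(-b_S-H_S(x)).$$
Let $\psi(x)=\exp(b_S+H_S(x^{\bar Q}))$. This function does not depend on $x_S$, and
$$W_2(\psi)\le\exp(\lambda w+\lambda w2^r)\le\Lambda .$$
By the definition of the detector,
$$\varphi_Q(x)=\chi_S(q)\,\chi_S(x)\,\psi(x)\,\mathbb P(S\subseteq I\mid x).$$
We insert this into (3), expand $\psi$, and condition on $\varrho$. This gives
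$$a_h(Q)=\chi_S(q)\sum_{U:\,U\cap S=\emptyset}\hat\psi(U)\;\mathbb E\Big[\mathbb 1\{S\subseteq I\}\,\chi_{U\setminus I}(x)\,\hat h_\varrho\big(S\cup(U\cap I)\big)\Big]. \tag{6}$$

**One of these coefficients is often large.** Let $Y$ be the maximum of $|\hat h_\varrho(V)|$ over the sets with $S\subseteq V\subseteq I$ and $|V|\le w+d$. Put $Y=0$ if $S\not\subseteq I$. All Fourier coefficients of $h_\varrho$ have absolute value at most $1$.

In (6), the sets with $|U|\le d$ contribute at most $\Lambda\,\mathbb EY$ in absolute value. The others contribute at most $2^{-d}W_2(\psi)\le\gamma/2$. Hence $\mathbb EY\ge\gamma/(2\Lambda)=2\beta$. Since $Y\le1$, we get $\mathbb P(Y\ge\beta)\ge\beta$.

When $Y\ge\beta$ and step 3 succeeds, step 4 outputs $Q$. There are at most $(2n+1)^w$ patterns of size at most $w$. The total failure probability is thus at most
$$(2n+1)^we^{-\beta K}+K\cdot\frac{\delta'}{2K}\le\delta'.$$
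The output has at most $16K\beta^{-2}3^{w+d}$ patterns. This number and the running time are polynomial. ∎

### B.6 Proof of Theorem 11

Each round uses fresh examples and fresh coins. With probability at least $1-\delta/2$, all estimates are accurate and all calls to $\mathrm{Search}$ succeed. We work on this event.

Suppose that none of the $M$ rounds stops. Then $\mathbb E_D[(f-g_m)u_m]\ge\gamma$ for every $m\le M$. We apply Proposition 13 at each point $x$ with $b=f(x)$, and we average these regret bounds over $D$:
$$M\gamma\le\sum_{m=1}^M\mathbb E_D[(f-g_m)u_m]\le\frac{\Lambda^2\ln2}{4\gamma}+\frac{M\gamma}2 .$$
This gives $M\le(\ln2)\Lambda^2/(2\gamma^2)$, which contradicts the choice of $M$.

So some round $m$ stops. Let $Q$ be empty or a sub-pattern of a short term.

- If $Q\in\mathcal L_m$, the stopping rule and (3) give $|a_f(Q)-a_{g_m}(Q)|\le2\gamma$.
- If $Q\notin\mathcal L_m$, then $|a_f(Q)|<\gamma$ by the hypothesis on $\mathcal J$, and $|a_{g_m}(Q)|<\gamma$ by Proposition 10. The same bound follows.

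Proposition 9 now gives $\mathbb E_D|f-g_m|\le\varepsilon/2$. The returned classifier errs only where $|f-g_m|\ge1/2$, so its error is at most $\varepsilon$. ∎

### B.7 Proof of Corollary 8

With probability at least $1-\delta/2$, all estimates in the hidden layers are accurate. Every non-empty retained pattern then satisfies $|a_f(Q)|\ge\tau/2$. By Proposition 5 there are at most $4\Lambda/\tau^2$ such patterns, so the algorithm does not abort. Moreover, every candidate with $|a_f(Q)|\ge\tau$ is retained.

Let $Q$ be a sub-pattern of a short term with $|a_f(Q)|\ge\gamma$. By heredity, $|a_f(Q')|\ge\tau$ for all $Q'\subseteq Q$. We show by induction that $\hat J_l$ contains every $Q'\subseteq Q$ with $|Q'|\le2^l$.

For $l=0$, such a pattern is empty or belongs to $J_0$, and so it is retained. A sub-pattern of size at most $2^{l+1}$ is the disjoint union of two sub-patterns of size at most $2^l$. It therefore belongs to $J_{l+1}$ and is retained. Since $2^L\ge w$, we conclude that $Q\in\hat J_L$. ∎

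## Appendix C. Proofs of Theorem 7 and of the learning theorems

### C.1 A negative moment bound

**Lemma 16.** *Let $\theta$ satisfy Assumption 3, let $V\subseteq[n]$, and let*
$$p(\theta)=\sum_{y\in\{-1,1\}^V}\mu(y)\,e^{\theta_V\cdot y}$$
*with real coefficients that are not all zero. With $c_\sigma=2\sqrt{8e/\sigma}$,*
$$\mathbb E\,|p(\theta)|^{-1/2}\le c_\sigma^{|V|}\,\big(\max_y|\mu(y)|\big)^{-1/2}.$$

*Proof.* Let $\vartheta$ be $\theta_i$ or $-\theta_i$. The variable $Z=e^{2\vartheta}$ has density at most $e^2/(2\sigma)\le4/\sigma$. So for every real $z$,
$$\mathbb E|Z-z|^{-1/2}=\int_0^\infty\mathbb P\big(|Z-z|<v^{-2}\big)\,dv\le\int_0^\infty\min\Big(1,\frac8{\sigma v^2}\Big)dv=2\sqrt{8/\sigma}.$$
For reals $\alpha\ne0$ and $\alpha'$, we have $|\alpha e^\vartheta+\alpha'e^{-\vartheta}|\ge e^{-1}|\alpha|\,|Z+\alpha'/\alpha|$. Hence
$$\mathbb E\,|\alpha e^\vartheta+\alpha'e^{-\vartheta}|^{-1/2}\le c_\sigma|\alpha|^{-1/2}. \tag{7}$$

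We argue by induction on $|V|$, the empty case being trivial. Let $y^*$ maximize $|\mu|$, choose $i\in V$, and put $\vartheta=y_i^*\theta_i$. Then $p=\alpha e^\vartheta+\alpha'e^{-\vartheta}$, where $\alpha$ and $\alpha'$ are sums of the same form in $\theta_{V\setminus\{i\}}$. The coefficient $\mu(y^*)$ occurs in $\alpha$. By the induction hypothesis, $\alpha\ne0$ almost surely. We apply (7) conditionally on $\theta_{V\setminus\{i\}}$, and then apply the induction hypothesis to $\alpha$. ∎

### C.2 Proof of Theorem 7

In this proof $\mathbb E$ and $\mathbb P$ refer to $\theta$, and $\langle\cdot\rangle_\theta$ denotes the mean under $D_\theta$. Assumption 3 forces $\sigma\le2$, so $B\ge1$.

Fix a short term $T$ and patterns $Q'\subseteq Q\subseteq T$. Write $R=Q\setminus Q'=(S,q)$ and $u=\Delta_{Q'}f$. The function $u$ does not depend on $\theta$, and $|u|\le2^w$. By (2) and (3),
$$a_f(Q')=\langle u\rangle_\theta,\qquad a_f(Q)=\langle u\,\varphi_R^\theta\rangle_\theta ,$$
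where $\varphi^\theta_R$ is the detector of $R$ for the field $D_\theta$. Let $\mathcal E$ be the event $|\langle u\rangle_\theta|\le\tau'$.

**Step 1: a fixed set of coordinates.** For $V\subseteq[n]$, put
$$X_V=\sum_{y\in\{-1,1\}^V}\big|\langle u\,\mathbb 1\{x_V=y\}\rangle_\theta\big|\le2^w .$$
Condition on $(\theta_i)_{i\notin V}$, and let
$$\mu(y)=\sum_{x:\,x_V=y}u(x)\exp\Big(H^0(x)+\sum_{i\notin V}\theta_ix_i\Big).$$
If $\mu$ vanishes identically, then $X_V=0$. Otherwise let $p$ be as in Lemma 16, and let $\mathcal Z$ be the partition function of $D_\theta$. Then
$$\langle u\rangle_\theta=\frac{p(\theta)}{\mathcal Z},\qquad X_V\le\frac{(2e)^{|V|}\max_y|\mu(y)|}{\mathcal Z}.$$
The partition function cancels in the ratio. By Lemma 16, the conditional mean of $(X_V/|\langle u\rangle_\theta|)^{1/2}$ is at most $(c_\sigma\sqrt{2e})^{|V|}=B^{|V|}$. On $\mathcal E$ we have, almost surely,
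$$X_V\le2^{w/2}\sqrt{\tau'}\,\big(X_V/|\langle u\rangle_\theta|\big)^{1/2}.$$
In both cases, integrating over the conditioning gives
$$\mathbb E[X_V\mathbb 1_{\mathcal E}]\le2^{w/2}B^{|V|}\sqrt{\tau'}. \tag{8}$$

**Step 2: expanding the detector.** Let $\varphi_R^0$ be the detector of $R$ for the energy $H^0$. It does not depend on $\theta$, and
$$\varphi_R^\theta(x)=\varphi_R^0(x)\exp\Big(-\sum_{i\in S}\theta_i(q_i+x_i)\Big).$$
The last factor is at most $e^{2w}$ and depends on $x$ only through $x_S$. Its product with $\chi_U$ is thus a function of $x_{U\cup S}$ bounded by $e^{2w}$. Expanding $\varphi_R^0$ in the Fourier basis, we get
$$|a_f(Q)|\le e^{2w}\sum_U\big|\widehat{\varphi_R^0}(U)\big|\,X_{U\cup S}.$$
By (8) and (4), and since $\sqrt2\,e^2\le11$,
$$\mathbb E\big[|a_f(Q)|\,\mathbb 1_{\mathcal E}\big]\le e^{2w}2^{w/2}B^w\,W_B(\varphi_R^0)\sqrt{\tau'}\le\Gamma\sqrt{\tau'} .$$

**Step 3: union bound.** By Markov's inequality,
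$$\mathbb P\big(|a_f(Q)|\ge\gamma',\ |a_f(Q')|\le\tau'\big)\le\Gamma\sqrt{\tau'}/\gamma' .$$
There are at most $s3^w$ triples $(T,Q,Q')$, and they do not depend on $\theta$. The theorem follows. ∎

### C.3 Proof of Theorems 1 and 12

**Proof of Theorem 1.** Set $\lambda=\lambda_0+2$. We configure ALIA with accuracy $\varepsilon/2$ and failure probability $\delta/4$, and $w,\gamma$ denote the corresponding values in (1). Choose
$$\tau=\Big(\frac{\delta\gamma}{12\,s\,3^w\,\Gamma}\Big)^2\le\frac\gamma2 .$$
Let $N$ be the bound of Section 2.5 on the number of examples that ALIA draws, and put
$$\zeta=\min\Big(\frac{\tau}{2^{w+2}},\ \frac{\delta}{8N},\ \frac\varepsilon4\Big).$$
The numbers $1/\tau$, $N$ and $1/\zeta$ are polynomial in $n,s,1/\varepsilon,1/\delta$.

The algorithm first applies Proposition 15 to $D=D_\theta$, with accuracy $\zeta$ and failure probability $\delta/4$. This gives an energy $\tilde H$, with field $\tilde D$. It then runs ALIA with $\tilde H$ on fresh examples.

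By Theorem 7, the pair $(D,f)$ is $(\gamma/2,2\tau)$-hereditary except with probability
$$2\sqrt2\,s\,3^w\,\Gamma\sqrt\tau/\gamma\le\delta/4 .$$
Condition on $\theta$ and $\tilde H$, and suppose that this heredity holds and that the estimation has succeeded.

The field $\tilde D$ has width at most $\lambda_0+1+\zeta\le\lambda$. Since $|\tilde H-H|\le\zeta$ everywhere, we have $\tilde D\ge e^{-2\zeta}D$. So the total variation distance between $D$ and $\tilde D$ is at most $2\zeta$.

For $|Q|\le w$ we have $|\Delta_Qf|\le2^w$. The effects of $Q$ under the two fields therefore differ by at most $2^{w+2}\zeta\le\tau\le\gamma/2$. It follows that $(\tilde D,f)$ is $(\gamma,\tau)$-hereditary.

If its examples came from $\tilde D$, then by Corollary 8 and Theorem 11, ALIA would return a classifier of error at most $\varepsilon/2$ under $\tilde D$, except with probability $\delta/4$. Drawing its at most $N$ examples from $D$ changes the probability of this outcome by at most $2N\zeta\le\delta/4$. The error of such a classifier under $D$ is at most $\varepsilon/2+2\zeta\le\varepsilon$. The four failure probabilities sum to at most $\delta$. ∎

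**Proof of Theorem 12.** First let $H$ be known. We replace the hidden layers by
$$\mathcal J=\{\emptyset\}\cup\mathrm{Search}(f,\delta/2),$$
evaluating $f$ by membership queries. By Proposition 10, this list has polynomial size and satisfies the hypothesis of Theorem 11 with probability at least $1-\delta/2$. So the output has error at most $\varepsilon$ with probability at least $1-\delta$.

Now let $H$ be unknown. Configure this algorithm with width bound $\lambda_0+1$, accuracy $\varepsilon/2$ and failure probability $\delta/4$. Let $N$ be a polynomial bound on the number of samples that it draws. Apply Proposition 15 with $\zeta=\min(\delta/(8N),\varepsilon/4)$ and failure probability $\delta/4$, and run the algorithm with $\tilde H$ on fresh samples.

When the estimation succeeds, $\tilde D$ has width at most $\lambda_0+1$ and is within total variation distance $2\zeta$ of $D$. As above, passing from $\tilde D$ to $D$ adds at most $\delta/4$ to the failure probability and at most $\varepsilon/2$ to the error. ∎
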